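# Lattices, Range Avoidance, and the Unprovability of the Dual Weak Pigeonhole Principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dual weak pigeonhole principle ($\mathsf{dwPHP}$) is the axiom that Jeřábek's theory $\mathsf{APC}_1$ adds to Cook's theory $\mathsf{PV}_1$. Range Avoidance ($\mathsf{Avoid}$) is its computational counterpart. The existing cryptographic evidence that the principle is unprovable, or that the problem is hard, rests on assumptions that include or imply $\mathsf{NP}\neq\mathsf{coNP}$.

We obtain both conclusions from the hardness of Learning with Errors (LWE) against ordinary randomized algorithms. Our main result is a reduction showing that, if $\mathsf{Avoid}\in\mathsf{FP}$, then LWE in dimension $n$ can be solved in time $2^{O(\sqrt n\log^3 n)}$. We then extend the reduction to Student–Teacher games. Consequently, if LWE requires time $2^{n^{1/2+\varepsilon}}$, then neither $\mathsf{PV}_1$ nor the approximate counting theory $\mathsf{APX}_1$ proves $\mathsf{dwPHP}$. This separates both theories from $\mathsf{APC}_1$, without oracles, under an assumption that follows from the worst-case quantum hardness of lattice problems.

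## 1 Introduction

### 1.1 Context and Motivation

Many probabilistic existence proofs end by observing that a function from a small set to a larger one must miss some point. For polynomial-time functions, this observation is the *dual weak pigeonhole principle*. Adding it to the theory $\mathsf{PV}_1$ of polynomial-time reasoning [Coo75] gives $\mathsf{APC}_1$ [Jeř07], the usual setting for formalizing randomized arguments. Chen, Li, Oliveira, and Williams [CLOW26] proposed an intermediate theory, $\mathsf{APX}_1$, which axiomatizes approximate counting directly. A basic question is whether the pigeonhole axiom adds anything to these weaker theories.

Korten, Li, Oliveira, and Ren [KLOR26] settled this question in the relativized setting. They showed that $\mathsf{APX}_1$ does not prove $\mathsf{dwPHP}$ for an oracle function, even with all true universal sentences added. They also showed that $\mathsf{APX}_1$ itself does not prove the weaker retraction principle for oracle functions. Here we consider the principle for explicit circuits.

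In that setting the question is tied to **Range Avoidance** [KKMP21, Kor21]: given a circuit $C\colon\{0,1\}^\ell\to\{0,1\}^{\ell+\sigma}$ with *stretch* $\sigma\ge1$, find a string outside its range. A polynomial-time algorithm for this problem would construct hard truth tables, rigid matrices, and many other objects.

Ilango, Li, and Williams [ILW23] showed that $\mathsf{Avoid}\notin\mathsf{FP}$, assuming subexponentially secure indistinguishability obfuscation and $\mathsf{NP}\ne\mathsf{coNP}$. A strengthening of the second assumption gives $\mathsf{PV}_1\nvdash\mathsf{dwPHP}$, and the argument extends to $\mathsf{APX}_1$ [CLOW26]. Later works replaced obfuscation by variants of LWE and LPN secure against nondeterministic adversaries [CL24], and then by demi-bits [Ila25, RWZ26, LRZ26]. Each of these sets of assumptions implies $\mathsf{NP}\neq\mathsf{coNP}$. A different route, due to Krajíček [Kra21], assumes the circuit upper bound $\mathsf{P}\subseteq\mathsf{SIZE}(n^d)$ for a fixed $d$.

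There are reasons to doubt that an ordinary reduction could work. A random string solves $\mathsf{Avoid}$ with probability at least $1-2^{-\sigma}$, so queries of large stretch can be answered by guessing. Even at stretch one, Li and Yang showed that a deterministic reduction making $O(\log n)$ queries can be simulated in $\mathsf{BPP}$ (see [HV26, Section 1]). Moreover, $\mathsf{BPP}^{\mathsf{Avoid}}\subseteq\mathsf{AM}\cap\mathsf{coAM}$ [GLS26]. To our knowledge, an $\mathsf{Avoid}$ oracle was not previously known to help in breaking any standard cryptographic assumption.

### 1.2 Results

We make two contributions.

1. We reduce LWE to $\mathsf{Avoid}$ in subexponential time. This bases the hardness of $\mathsf{Avoid}$ on a falsifiable assumption, and on a worst-case assumption about lattices.
2. Under the same assumption, we show that $\mathsf{dwPHP}$ for explicit circuits is unprovable in $\mathsf{PV}_1$ and in $\mathsf{APX}_1$.

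#### 1.2.1 Range Avoidance and Learning with Errors

LWE asks to distinguish $(U,Us+e)$ from uniform. Here $U$ is a random matrix over $\mathbb Z_Q$ with $n$ columns, $s$ is a random vector, and the entries of $e$ are drawn from a distribution $\chi$. We call $(Q,\chi)$ *admissible* if $Q=Q(n)$ is a polynomially bounded power of two and $\chi$ is an efficiently samplable distribution on the integers of $[-B,B]$, where $B\geq 1$ and $Q/B\ge n^6$.

> **Assumption 1.1.** There are admissible $(Q,\chi)$ and $\varepsilon>0$ such that every randomized algorithm running in time $2^{n^{1/2+\varepsilon}}$ on polynomially many samples has advantage $n^{-\omega(1)}$ against LWE.

The best known algorithms for these parameters take time $2^{\Omega(n)}$. The assumption follows from the corresponding quantum hardness of worst-case lattice problems (Section 2.4). It is not known to imply $\mathsf{NP}\ne\mathsf{coNP}$.

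**Theorem 1.2 (Reduction from LWE to $\mathsf{Avoid}$).** *Let $(Q,\chi)$ be admissible, and let $\sigma=\sigma(n)$ be efficiently computable, with $1\le\sigma\le\sqrt n/\log^2n$ for large $n$. There is a randomized algorithm that, with any $\mathsf{Avoid}$ oracle, has advantage $\Omega(1/(n\log n))$ against LWE. It uses $O(n\log^2n)$ samples and runs in time*
$$2^{O((\sigma+\log n)\sqrt n\log^2 n)}.$$
*Its queries are non-adaptive. Each is an $\mathsf{NC}^1$ circuit of size $\mathrm{poly}(n)$ with $\Theta(n\log^2n)$ inputs and stretch $\sigma$.*

**Corollary 1.3 (Hardness of $\mathsf{Avoid}$).**

1. *Under Assumption 1.1, $\mathsf{Avoid}$ has no deterministic or zero-error polynomial-time algorithm. This holds even for circuits in which each output depends on at most four inputs.*
2. *Under Assumption 1.1, $\mathsf{prBPP}^{\mathsf{Avoid}}\ne\mathsf{prBPP}$.*
3. *If $\mathsf{Avoid}\in\mathsf{FP}$, then $\mathsf{GapSVP}$ with approximation factor $\widetilde O(n^8)$ has a quantum algorithm running in time $2^{O(\sqrt n\log^3n)}$.*
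4. *Suppose that, for some admissible $(Q,\chi)$, the hardness in Assumption 1.1 holds against time $2^{n^{1-\delta}}$ for every $\delta>0$. Then, for every $\gamma\in(0,1/2)$, no deterministic algorithm solves $\mathsf{Avoid}$ on circuits with $\ell$ inputs and stretch at least $\ell^{1/2-\gamma}$ in time $2^{\ell^{1-\gamma}}\mathrm{poly}(\|C\|)$.*

#### 1.2.2 Approximate Counting and the Dual Weak Pigeonhole Principle

Let $\mathsf{True}_\forall\mathsf{APX}_1$ be the unrelativized form of the true universal theory studied in [KLOR26]. It contains $\mathsf{APX}_1$ and every true universal sentence in the language of $\mathsf{PV}_1$.

**Theorem 1.4 (Unprovability of $\mathsf{dwPHP}$).** *Under Assumption 1.1,*
$$\mathsf{True}_\forall\mathsf{APX}_1\nvdash\mathsf{dwPHP}.$$
*In particular, $\mathsf{APC}_1$ is not $\forall\Sigma^b_2$-conservative over $\mathsf{PV}_1$ or over $\mathsf{APX}_1$.*

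> **Remark (Scope of the results).** We need hardness exponent greater than $1/2$, and we do not know how to use merely polynomial hardness of LWE. Our circuits have small stretch, whereas the earlier assumptions give hardness for large stretch, and in several cases against nondeterministic algorithms. A restriction on the stretch is inherent in reductions like ours: $K$ queries of stretch $\sigma$ can be answered by guessing, with error at most $K2^{-\sigma}$. We do not settle whether unrelativized $\mathsf{APX}_1$ proves the retraction principle.

### 1.3 Techniques

**The reduction (Theorem 1.2).** A single answer from an $\mathsf{Avoid}$ oracle is hardly better than a guess. What guessing cannot provide is a long list of answers that are *all* correct. We therefore feed the answers to Gaussian elimination, which needs error-free equations.

After a standard transformation, we have LWE samples $(a,aZ+e)$ with a secret binary matrix $Z\in\{0,1\}^{N\times k}$, where $N=\Theta(n\log n)$. For a modulus $q$ slightly larger than $\sqrt N$, consider the hidden set
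$$H_Z=\{(u,uZ):u\in\mathbb Z_q^N\}\subseteq\mathbb Z_q^{N+k}.$$
Without knowing $Z$, we build an expanding circuit whose range contains all of $H_Z$.

The circuit takes a subset sum of the samples and rounds it to a pair $(u,v)$ modulo $q$. Typically, each coordinate of $v$ is within about $\sqrt N$ of the corresponding coordinate of $uZ$. The circuit reads the correction from its input. This takes one bit fewer, in each of $k$ coordinates, than writing down $v$. The $k$ saved bits pay for the stretch, and for the $O(\log N)$ extra input bits needed to reach every $u$.

It is enough that each $u$ be reached by *one* subset sum with small rounding error. This is why $q\approx\sqrt N$ suffices. Requiring small error in every one of our subexponentially many uses of rounding would force $q\approx N$.

Every non-output $(u,v)$ now satisfies $v\ne uZ$. This disequation is a polynomial equation over $\mathbb F_2$ of degree less than $kq$, so linearization detects the structure in time $N^{O(kq)}$. If the samples are uniform instead, a hidden shift makes the answers uniform.

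Several ingredients are known:

- Binary secrets come from [GKPV10], and the rounding is a form of modulus switching [BLP+13].
- The covering argument is in the style of Sipser and Lautemann [Sip83, Lau83]. Ilango [Ila25] also builds $\mathsf{Avoid}$ instances from random shifts.
- Linearization was applied to disequations in [FIM+03, Iva07] and to LWE in [AG11].
- Chen, Liu, and Zhandry [CLZ22] use quantum measurements to exclude a value before linearizing.

The new step is the expanding circuit that covers $H_Z$, which lets an $\mathsf{Avoid}$ oracle do the excluding.

**Unprovability (Theorem 1.4).** A proof of $\mathsf{dwPHP}$ yields a Student that finds a non-output after seeing a constant number $r$ of preimages. Earlier arguments supply these preimages nondeterministically. We must compute them, and our circuits have no trapdoor.

As in [KPT91, CT06], we make the Student play on several instances at once. We choose them in dimensions $n,n^3,n^9,\dots$, and refute the $i$-th proposal on the $i$-th instance. All the instances have size polynomial in $n$, so the Student is efficient with respect to each of them. Yet exhaustive search on the earlier instances is cheap compared with the hardness of the next one.

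## 2 Preliminaries

### 2.1 Basic Notation

We write $\|x\|$ for bit length and $\|v\|_\infty$ for the maximum absolute value of an entry. Logarithms are in base two, and $\mathrm{SD}$ denotes statistical distance. An $\mathsf{Avoid}$ *oracle* is any function that maps each expanding circuit to a string outside its range. A reduction must work with every such oracle.

We use the leftover hash lemma in the following form. It applies to any modulus, because the difference of two distinct Boolean vectors has an entry $\pm1$.

**Lemma 2.1 ([HILL99]).** *Let $g_1,\dots,g_m$ be independent and uniform in $\mathbb Z_Q^d$, and let $w$ be uniform in $\{0,1\}^m$. The expectation, over the $g_i$, of the statistical distance between $\sum_iw_ig_i$ and the uniform distribution is at most $\frac12\sqrt{Q^d/2^m}$.*

### 2.2 Bounded Arithmetic and Theory $\mathsf{APX}_1$

The theory $\mathsf{PV}_1$ is universal and has a function symbol for each polynomial-time algorithm. The language of $\mathsf{APX}_1$ adds a symbol $\mathsf P(C,z)$ of polynomially bounded output length, together with symbols for polynomial-time algorithms with oracle $\mathsf P$. We refer to [CLOW26, KLOR26] for the axioms. We only need that they are universal and hold in every standard model.

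In a *standard model*, the universe consists of the binary strings, and $\mathsf P(C,z)$ is a rational in $[0,1]$ within $1/\|z\|$ of the acceptance probability of the circuit $C$. The value is exact if $C$ does not read its input. The theory $\mathsf{True}_\forall\mathsf{APX}_1$ consists of the universal sentences true in all standard models.

We use the following $\forall\Sigma^b_2$ form of the principle, which is a theorem of $\mathsf{APC}_1$.

> $\mathsf{dwPHP}$: for every circuit $C\colon\{0,1\}^\ell\to\{0,1\}^{\ell+1}$ there is $y\in\{0,1\}^{\ell+1}$ such that $C(x)\ne y$ for all $x\in\{0,1\}^\ell$.

### 2.3 Witnessing

**Theorem 2.2 ([KPT91]).** *If a universal theory proves $\forall C\,\exists y\,\forall x\,\varphi(C,y,x)$, with $\varphi$ quantifier-free, then for some terms $\tau_1,\dots,\tau_r$ it proves*
$$\forall C\,\forall x_1\cdots\forall x_r\ \bigvee_{i=1}^r\varphi\big(C,\tau_i(C,x_1,\dots,x_{i-1}),x_i\big).$$

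### 2.4 Learning with Errors

An LWE instance with $m_0$ samples is $(U,Us+e)$, where $U\in\mathbb Z_Q^{m_0\times n}$ and $s\in\mathbb Z_Q^n$ are uniform and $e\gets\chi^{m_0}$. The *advantage* of an algorithm is its acceptance probability on such instances minus its acceptance probability on uniform ones. We assume that $Q(n)$ and $B(n)$ are efficiently computable.

**Theorem 2.3 ([Reg09, PRS17]).** *Let $\alpha\in(0,1)$, and let $Q$ be an integer with $\alpha Q>2\sqrt n$. There is a polynomial-time quantum reduction from $n$-dimensional $\mathsf{GapSVP}$ with factor $\widetilde O(n/\alpha)$ to obtaining inverse-polynomial advantage against LWE with dimension $n$, modulus $Q$, and Gaussian noise of parameter $\alpha Q$.*

Take $\alpha=n^{-7}$, and let $Q$ be the least power of two that is at least $n^8$. Round the noise to integers and truncate it at $B=\lceil\alpha Q\log n\rceil$. This gives admissible parameters for large $n$, and the truncation has a negligible effect on polynomially many samples. Thus Assumption 1.1 holds if, for some $\varepsilon>0$, no quantum algorithm running in time $2^{n^{1/2+\varepsilon}}$ solves $\mathsf{GapSVP}$ with factor $\widetilde O(n^8)$ in infinitely many dimensions.

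## 3 Range Avoidance and Learning with Errors

In this section, we prove Theorem 1.2 and Corollary 1.3. Fix admissible $(Q,\chi)$ and $\sigma$ as in Theorem 1.2, and let $n$ be sufficiently large.

### 3.1 Parameters and Binary Secrets

Write $\langle x\rangle$ for the least power of two that is at least $x$. In this order, set
$$
\begin{aligned}
&N=2n\log Q, && W=\big\langle 4+\sqrt{N\log N}\big\rangle, && q=4W,\qquad \Delta=Q/q,\\
&m=N\log q+2, && R=\langle N(\log q+2)\rangle, && k=\sigma+\log R+2,\\
&m_0=6N\log Q, && B_1=\langle 8m_0k(N+1)B\rangle, && L=(N+k)\log q,\\
&D=kq, && t=2^D\big((L+1)^D+10\big).
\end{aligned}
$$
Then $N=\Theta(n\log n)$, $q=\Theta(\sqrt n\log n)$, and $k=\sigma+O(\log n)\le N/4$. The quantities $m,m_0,L$ are $\Theta(n\log^2n)$. Hence $q(m+1)m_0B_1=\widetilde O(n^5)\cdot B\le Q$. It follows that $\Delta$ is a power of two and
$$\Delta\ge(m+1)m_0B_1\ge N.\tag{3.1}$$
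Moreover,
$$t=2^{O((\sigma+\log n)\sqrt n\log^2n)}=2^{o(N)}.\tag{3.2}$$

A *base* is a matrix in $\mathbb Z_Q^{m_0\times(N+k)}$. A *planted base* is a random matrix
$$X=(A\mid AZ+E),$$
where $A\in\mathbb Z_Q^{m_0\times N}$, $Z\in\{0,1\}^{N\times k}$, and $E\in\{-B_1,\dots,B_1-1\}^{m_0\times k}$ are independent and uniform.

**Lemma 3.1 (Binary secrets).** *Suppose an algorithm accepts a planted base with probability at least $1/2$ more than it accepts a uniform base. Then one call to it and $\mathrm{poly}(n)$ further time give advantage at least $1/(12N)$ against LWE with $m_0$ samples.*

This is a variant of the argument of [GKPV10]. We prove it in Appendix A.

### 3.2 Circuits that Cover a Hidden Set

Every $a\in\mathbb Z_Q$ can be written uniquely as
$$a=\Delta\cdot\mathrm{rd}(a)+\rho(a),$$
where $\mathrm{rd}(a)\in\mathbb Z_q$ and $\rho(a)$ is an integer in $[-\Delta/2,\Delta/2)$. We apply these maps to row vectors coordinatewise. Using binary notation in each coordinate, we identify $\mathbb Z_q^{N+k}$ with $\{0,1\}^L$. Sums and differences of these points are taken in $\mathbb Z_q^{N+k}$.

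**Definition 3.2.** A *key* is an array $\Gamma=(g_{\nu,i})$ of vectors in $\mathbb Z_Q^{N+k}$, indexed by $0\le\nu<R$ and $0\le i\le m$. Its circuit is
$$C_\Gamma(\nu,x,d)=\mathrm{rd}\Big(g_{\nu,0}+\sum_{i=1}^m x_ig_{\nu,i}\Big)+(0,d)\in\mathbb Z_q^{N+k},$$
where $x\in\{0,1\}^m$ and $d\in\{-W,\dots,W-1\}^k$.

The circuit has $L$ output bits. Its number of input bits is
$$\log R+m+k(\log q-1)=L+\log R+2-k=L-\sigma,$$
so its stretch is $\sigma$. It performs only table look-up, iterated addition, and extraction of bits. Therefore it is an $\mathsf{NC}^1$ circuit that can be constructed from $\Gamma$ in polynomial time.

For $h\in\mathbb Z_q^{N+k}$, let $\Gamma+h$ be the key obtained by adding $\Delta h$ to every $g_{\nu,0}$. Then
$$\mathrm{Range}(C_{\Gamma+h})=\mathrm{Range}(C_\Gamma)+h.\tag{3.3}$$

Write $g_{\nu,i}=(a_{\nu,i},b_{\nu,i})$ with $a_{\nu,i}\in\mathbb Z_Q^N$, and put $a_\nu(x)=a_{\nu,0}+\sum_ix_ia_{\nu,i}$. Fix $Z\in\{0,1\}^{N\times k}$, and let $H_Z=\{(u,uZ):u\in\mathbb Z_q^N\}$.

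- The key is *$Z$-close* if each $b_{\nu,i}$ equals $a_{\nu,i}Z+e_{\nu,i}$ for an integer vector with $\|e_{\nu,i}\|_\infty\le m_0B_1$.
- The key is *$Z$-covering* if for every $u\in\mathbb Z_q^N$ there are $\nu,x$ such that $a=a_\nu(x)$ satisfies
$$\mathrm{rd}(a)=u\qquad\text{and}\qquad\|\rho(a)Z\|_\infty\le(W-3)\Delta.\tag{3.4}$$

The second property depends only on $Z$ and the vectors $a_{\nu,i}$.

**Lemma 3.3 (Covering).** *For every $Z\in\{0,1\}^{N\times k}$:*

1. *If the $a_{\nu,i}$ are independent and uniform, then $\Gamma$ is $Z$-covering with probability at least $1-2^{-2N}$.*
2. *If $\Gamma$ is $Z$-close and $Z$-covering, then $H_Z\subseteq\mathrm{Range}(C_\Gamma)$.*

*Proof.* (1) Let $a\in\mathbb Z_Q^N$ be uniform. Then $\mathrm{rd}(a)$ is uniform and independent of $\rho(a)$. The coordinates of $\rho(a)$ are independent, have mean $-1/2$, and lie in an interval of length $\Delta$.

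For a column $z$ of $Z$, the mean of $\rho(a)z$ has absolute value at most $N/2\le\Delta$. Hoeffding's inequality gives
$$\Pr\big[|\rho(a)z|>(W-3)\Delta\big]\le2e^{-2(W-4)^2/N}\le 2/N^2.$$
Taking a union bound over the $k$ columns, we see that for each $u$, condition (3.4) holds with probability at least $q^{-N}/2$.

Fix $u$ and $\nu$. The $2^m=4q^N$ vectors $a_\nu(x)$ are uniform and pairwise independent. Indeed, for $x\ne x'$, the difference $a_\nu(x)-a_\nu(x')$ is uniform and does not involve $a_{\nu,0}$. The number of these vectors satisfying (3.4) thus has mean at least $2$ and variance at most its mean. By Chebyshev's inequality, it is zero with probability at most $1/2$.

The $R$ values of $\nu$ give independent trials. Hence some $u$ is missed with probability at most $q^N2^{-R}\le2^{-2N}$.

(2) Given $u$, choose $\nu,x$ satisfying (3.4), and let $(a,b)=g_{\nu,0}+\sum_ix_ig_{\nu,i}$. By $Z$-closeness and (3.1), we have $b=aZ+e$ with $\|e\|_\infty\le\Delta$. Therefore
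$$b=\Delta\cdot uZ+\big(\rho(a)Z+e\big),\qquad\|\rho(a)Z+e\|_\infty\le(W-2)\Delta.$$
It follows that $\mathrm{rd}(b)=uZ+c$ for an integer vector $c$ with $\|c\|_\infty\le W-2$. Then $C_\Gamma(\nu,x,-c)=(u,uZ)$. ∎

### 3.3 Non-Outputs and Low-Degree Equations

Call a list of points of $\{0,1\}^L$ *degenerate* if some nonzero multilinear polynomial over $\mathbb F_2$ of degree at most $D$ vanishes on all of them. There are at most $(L+1)^D$ monomials of such degree. Gaussian elimination therefore decides degeneracy in time polynomial in $t$ and the length of the list.

**Lemma 3.4 (Linearization).**

1. *For every $Z$, every list of points outside $H_Z$ is degenerate.*
2. *A list of at least $t$ independent uniform points is degenerate with probability at most $1/100$.*

*Proof.* (1) For $y=(u,v)$, regard the coordinates as integers in $\{0,\dots,q-1\}$, and put
$$f_j(y)=\sum_{i=1}^NZ_{ij}u_i+(q-1)v_j\qquad(1\le j\le k).$$
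Then $y\in H_Z$ if and only if $q$ divides every $f_j(y)$.

Each $f_j$ is a non-negative integer combination of the bits of $y$. List each bit as many times as its coefficient. Then $\binom{f_j(y)}{2^c}$ is the elementary symmetric polynomial of degree $2^c$ in this list. By Lucas' theorem, its parity is the $c$-th binary digit of $f_j(y)$. The indicator function of $H_Z$ is therefore
$$\prod_{j=1}^k\ \prod_{c=0}^{\log q-1}\left(1+\binom{f_j(y)}{2^c}\right)\pmod 2.$$
This polynomial has degree at most $k(q-1)\le D$. It vanishes outside $H_Z$ and equals $1$ at the origin, so its multilinearization is as required.

(2) A nonzero multilinear polynomial of degree at most $D$ is nonzero on at least a $2^{-D}$ fraction of the cube. Put $M=(L+1)^D$. A union bound over polynomials bounds the probability by
$$2^M(1-2^{-D})^t\le2^Me^{-(M+10)}<1/100.\qquad∎$$

### 3.4 A Hard Distribution of Instances

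Given a base $X$, we *derive* a key by setting $g_{\nu,i}=w_{\nu,i}X$, with independent uniform $w_{\nu,i}\in\{0,1\}^{m_0}$. We define two distributions on keys, both samplable in polynomial time.

- $\mathsf{Null}$ is the uniform distribution.
- $\mathsf{Planted}$ is the distribution of $\Gamma+h$, where $\Gamma$ is derived from a planted base and $h\in\mathbb Z_q^{N+k}$ is uniform.

A *solver* is a randomized procedure that maps keys to $\{0,1\}^L\cup\{\bot\}$. The next lemma allows the solver to answer only rarely. We will need this in Section 4.

**Lemma 3.5 (Main lemma).** *Let $\mu\in(0,1]$ satisfy $K:=\lceil8t/\mu\rceil\le2^N$. Suppose that a solver $\mathcal S$ satisfies*
$$\Pr_{\Gamma\gets\mathsf{Null}}[\mathcal S(\Gamma)\ne\bot]\ge\mu\qquad\text{and}\qquad\Pr_{\Gamma\gets\mathsf{Planted}}[\mathcal S(\Gamma)\in\mathrm{Range}(C_\Gamma)]\le\frac{\mu}{1000\,t}.$$
*Then $K$ non-adaptive calls to $\mathcal S$ and $\mathrm{poly}(K,n)$ further time give advantage at least $1/(12N)$ against LWE with $m_0$ samples.*

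*Proof.* By Lemma 3.1, it suffices to distinguish planted bases from uniform ones. On input $X$, run the following test.

> For $i=1,\dots,K$, independently derive a key $\Gamma_i$ from $X$, choose a uniform $h_i\in\mathbb Z_q^{N+k}$, and compute $y_i=\mathcal S(\Gamma_i+h_i)$. Accept if and only if the list of points $y_i-h_i$, over all $i$ with $y_i\ne\bot$, is degenerate.

**Uniform base.** Let $\delta(X)$ be the distance of $wX$ from uniform, for uniform $w\in\{0,1\}^{m_0}$. By Lemma 2.1 and $k\le N$, we have $\mathbb E[\delta(X)]\le2^{-2N}$. For fixed $X$, the keys are within distance $KR(m+1)\delta(X)$ of independent uniform keys. The expectation of this bound is $o(1)$.

Suppose that the keys are independent and uniform. Then the shifts $h_i$ are independent of the shifted keys $\Gamma_i+h_i$, and hence of all the answers. Conditioned on the answers, the listed points are therefore independent and uniform.

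Their number is binomial with mean at least $8t$. Since $t\ge10$, Chebyshev's inequality shows that it is below $t$ with probability at most $1/50$. By Lemma 3.4(2), the test accepts a uniform base with probability at most $1/50+1/100+o(1)\le1/10$.

**Planted base.** Let $X=(A\mid AZ+E)$. Every derived key is $Z$-close, because $\|wE\|_\infty\le m_0B_1$.

The matrix $A$ is uniform and independent of $Z$. By Lemma 2.1, for each fixed $Z$, the vectors $a_{\nu,i}$ of one derived key are jointly within distance $R(m+1)2^{-2N}$ of uniform. By Lemma 3.3, we have $H_Z\subseteq\mathrm{Range}(C_{\Gamma_i})$ for all $i$, except with probability
$$K\big(R(m+1)+1\big)2^{-2N}=o(1).$$

Each $\Gamma_i+h_i$ has distribution $\mathsf{Planted}$. By a union bound, some answer lies in the range of its circuit with probability at most $K\mu/(1000t)\le9/1000$.

If neither failure occurs, (3.3) shows that every listed point lies outside $H_Z$. The list is then degenerate by Lemma 3.4(1). So the test accepts a planted base with probability at least $9/10$. ∎

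### 3.5 Hardness of Range Avoidance

*Proof of Theorem 1.2.* Let $\mathcal S(\Gamma)$ be the oracle's answer on $C_\Gamma$. This solver always answers and never errs. Apply Lemma 3.5 with $\mu=1$. The bound $K\le 2^N$ and the running time follow from (3.2). ∎

*Proof of Corollary 1.3.* For the first three items take $\sigma=1$, so that $t=2^{O(\sqrt n\log^3n)}$.

(1) Stop a zero-error algorithm after twice its expected running time, and output $\bot$ if it has not finished. This gives a solver that satisfies Lemma 3.5 with $\mu=1/2$, contradicting Assumption 1.1. The claim about four inputs follows because $\mathsf{Avoid}$ for $\mathsf{NC}^1$ circuits reduces in polynomial time to $\mathsf{Avoid}$ for $\mathsf{NC}^0_4$ circuits [RSW22].

(2) Consider the test from Lemma 3.5 with $\mu=1$. Call $(X,1^t)$ a yes-instance if the test accepts $X$ with probability at least $2/3$ for every $\mathsf{Avoid}$ oracle. Call it a no-instance if this probability is at most $1/3$ for every oracle. This promise problem is in $\mathsf{prBPP}^{\mathsf{Avoid}}$.

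The event that some derived key fails to be $Z$-covering does not depend on the oracle, and neither does $\delta(X)$. The proof of Lemma 3.5 and Markov's inequality therefore show that planted bases give yes-instances, and uniform bases give no-instances, each with probability $1-o(1)$. A $\mathsf{prBPP}$ algorithm, after error reduction, would distinguish them in time $\mathrm{poly}(t)$. By Lemma 3.1, this contradicts Assumption 1.1.

(3) Combine Theorem 1.2 with Theorem 2.3, using the parameters of Section 2.4.

(4) Take $\sigma=\lceil n^{1/2-\gamma/2}\rceil$. The queries have $\ell=\Theta(n\log^2n)$ inputs, so $\sigma\ge\ell^{1/2-\gamma}$. The supposed algorithm and Theorem 1.2 would give a distinguisher running in time at most $2^{n^{1-\gamma/3}}$. ∎

## 4 Unprovability of $\mathsf{dwPHP}$ in $\mathsf{APX}_1$

In this section, we prove Theorem 1.4.

### 4.1 From Proofs to Students

Consider the following game on a circuit $C$ of stretch one. In each of $r$ rounds, the Student proposes a string $y$ of the output length of $C$. The Teacher either returns some $x$ with $C(x)=y$ or stops. The Teacher *wins* if it returns a preimage in all $r$ rounds.

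**Lemma 4.1.** *If $\mathsf{True}_\forall\mathsf{APX}_1\vdash\mathsf{dwPHP}$, then there are a power of two $r$ and a randomized polynomial-time Student such that, on every $C$, every Teacher wins with probability at most $2^{-\|C\|}$.*

*Proof.* Apply Theorem 2.2, adding terms if necessary so that $r$ is a power of two. The Student proposes $\tau_i(C,x_1,\dots,x_{i-1})$ in round $i$. If this string has the wrong length, it proposes the zero string instead. In any standard model, the disjunction in Theorem 2.2 implies that no Teacher wins.

The terms are polynomial-time algorithms with oracle $\mathsf P$. We answer each new query to $\mathsf P$ by sampling inputs to the queried circuit and rounding the empirical mean to the required precision. Repeated queries receive the stored answer. Circuits that do not read their input receive their exact value.

By Hoeffding's inequality, polynomially many samples ensure that all answers are valid, except with probability $2^{-\|C\|}$. Any finite collection of valid answers extends to a standard model. In that model the terms take exactly the values computed in the simulation, so the Teacher does not win. ∎

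### 4.2 A Teacher that Wins

*Proof of Theorem 1.4.* Suppose that the theory proves $\mathsf{dwPHP}$, and take $r$ and the Student from Lemma 4.1. We use the construction of Section 3 with the constant stretch $\sigma=1+\log r$, in the dimensions
$$n_i=n^{3^{i-1}}\qquad(1\le i\le r).$$
Let $N_i,L_i,t_i$ be the values of $N,L,t$ in dimension $n_i$. Define $\mu_0=1$ and $\mu_i=\mu_{i-1}/(1000t_i)$. Since $r$ is constant, (3.2) gives
$$1/\mu_i=2^{O(\sqrt{n_i}\log^3n_i)}.\tag{4.1}$$

**Step I: Combining the instances.** Given keys $\Gamma_1,\dots,\Gamma_r$ in these dimensions, write $C_i=C_{\Gamma_i}$ and $L^*=\sum_iL_i$. Define a circuit $C$ whose input consists of an index $i$, an input $x$ for $C_i$, and strings $y_j\in\{0,1\}^{L_j}$ for $j\ne i$. Its output is
$$(y_1,\dots,y_{i-1},C_i(x),y_{i+1},\dots,y_r).$$
The input length is $\log r+L^*-\sigma=L^*-1$, so $C$ has stretch one. Its size is polynomial in $n$, and $\|C\|\ge n_r$. A preimage of the $i$-th block of a string under $C_i$ immediately gives a preimage of the whole string under $C$.

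Our Teacher acts as follows. In round $j$, it searches exhaustively for the first preimage under $C_j$ of the $j$-th block of the proposal. If it finds one, it returns the corresponding preimage under $C$. Otherwise it stops. Round $j$ takes time $2^{O(n_j\log^2n_j)}$.

**Step II: A hybrid argument.** For $0\le i\le r$, sample $\Gamma_1,\dots,\Gamma_i$ from $\mathsf{Planted}$ and the remaining keys from $\mathsf{Null}$, all independently. Let $p_i$ be the probability that the Teacher returns a preimage in each of the first $i$ rounds on the resulting circuit.

**Claim.** *For every $i\le r$, we have $p_i\ge\mu_i$ for all sufficiently large $n$.*

We argue by induction, starting from $p_0=1$. For $i\ge1$, define a solver $\mathcal S_i$ in dimension $n_i$. On input $\Gamma$, it does the following.

1. Set $\Gamma_i=\Gamma$. Sample the earlier keys from $\mathsf{Planted}$ and the later keys from $\mathsf{Null}$.
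2. Simulate the first $i-1$ rounds of the game. If the Teacher stops, output $\bot$.
3. Otherwise, output the $i$-th block of the Student's $i$-th proposal.

The Student runs in time polynomial in $n$. For $j<i$ we have $n_j\log^2n_j=o(\sqrt{n_i})$. Hence $\mathcal S_i$ runs in time $2^{O(\sqrt{n_i})}$. By construction,
$$\Pr_{\Gamma\gets\mathsf{Null}}[\mathcal S_i(\Gamma)\ne\bot]=p_{i-1},\qquad\Pr_{\Gamma\gets\mathsf{Planted}}[\mathcal S_i(\Gamma)\in\mathrm{Range}(C_\Gamma)]=p_i.$$

Suppose that $p_i<\mu_i$ for infinitely many $n$. For all large such $n$, the induction hypothesis gives $p_{i-1}\ge\mu_{i-1}$, and (4.1) gives $\lceil8t_i/\mu_{i-1}\rceil\le2^{N_i}$. Lemma 3.5 then applies with $\mu=\mu_{i-1}$. It yields a single algorithm with advantage at least $1/(12N_i)$ against LWE, in infinitely many dimensions $n_i$, running in time $2^{O(\sqrt{n_i}\log^3n_i)}$. This contradicts Assumption 1.1 and proves the claim.

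**Step III: The contradiction.** When all keys are planted, the Teacher wins with probability $p_r$. By the claim and (4.1), for large $n$,
$$p_r\ge\mu_r>2^{-n_r}.$$
But Lemma 4.1 bounds its winning probability by $2^{-\|C\|}\le2^{-n_r}$ on every circuit in the support. This is a contradiction.

Finally, $\mathsf{PV}_1$ and $\mathsf{APX}_1$ are contained in $\mathsf{True}_\forall\mathsf{APX}_1$, while $\mathsf{APC}_1$ proves $\mathsf{dwPHP}$. The non-conservativity statements follow. ∎

## A Reduction to Binary Secrets

*Proof of Lemma 3.1.* Let $A,Z,E$ be as in a planted base. Independently, choose uniform matrices
$$U\in\mathbb Z_Q^{m_0\times n},\quad V\in\mathbb Z_Q^{n\times N},\quad S\in\mathbb Z_Q^{n\times k},\quad Y\in\mathbb Z_Q^{m_0\times k},$$
and let $F\gets\chi^{m_0\times N}$ and $F'\gets\chi^{m_0\times k}$. Put $A'=UV+F$, and consider the hybrids
$$
\begin{aligned}
X_0&=(A\mid AZ+E), & X_1&=(A'\mid A'Z+E),\\
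X_2&=(A'\mid UVZ+F'+E), & X_3&=(A'\mid US+F'+E),\\
X_4&=(A'\mid Y+E), & X_5&=(A\mid Y+E).
\end{aligned}
$$
Here $X_0$ is a planted base and $X_5$ is uniform.

Two of the transitions are statistical. First, fix everything except $E$. The right blocks of $X_1$ and $X_2$ differ by $FZ-F'$, whose entries have absolute value at most $(N+1)B$. Hence
$$\mathrm{SD}(X_1,X_2)\le\frac{m_0k(N+1)B}{2B_1}\le\frac1{16}.$$
Second, apply Lemma 2.1 to each column of $VZ$. It shows that $(V,VZ)$ is within distance $\frac k2\sqrt{Q^n/2^N}=\frac k2Q^{-n/2}$ of $(V,S)$. Thus $\mathrm{SD}(X_2,X_3)\le1/16$.

The decreases in acceptance probability along $X_0\to X_1$, $X_3\to X_4$, and $X_4\to X_5$ therefore sum to at least $1/4$. Carry out these three transitions one column at a time, in a total of $2N+k\le3N$ steps. Each step exchanges a uniform column with a column $Us+e$, where $s$ and $e$ are used nowhere else. Given $U$ and that column, the rest of the hybrid can be sampled in polynomial time.

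The LWE distinguisher chooses one of these steps uniformly, inserts its challenge, and runs the given algorithm. It negates the answer if the step belongs to $X_0\to X_1$, since those steps go from uniform to LWE. Its advantage is the average decrease over the steps, which is at least $1/(12N)$. ∎
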